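\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ha}{\mathbf{a}}
\newcommand{\hb}{\mathbf{b}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\fit}{\operatorname{fit}}
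\newcommand{\IP}{\operatorname{IP}}
\newcommand{\blank}{\mathsf{blank}}
\newcommand{\killed}{\mathsf{kill}}

\title{A Quadratic Failure of the Direct Sum Property for Total Functions\\ in Deterministic Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice and Bob are given many instances of a total Boolean function $f$, and one instance costs $D(f)$ bits of deterministic communication. How few bits per instance can they spend? Feder, Kushilevitz, Naor and Nisan showed that about $\sqrt{D(f)}$ are necessary. Mackenzie and Saffidine gave functions for which a small constant fraction of $D(f)$ can be saved.

We show that the square root is the right answer. We construct total Boolean functions $f$ of unbounded complexity for which polynomially many instances can be solved with $O(\sqrt{D(f)}\log^6 D(f))$ bits each. The known direct sum theorem and XOR lemma for deterministic communication are therefore optimal up to logarithmic factors.

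The proof starts from a game that is cheap to play in a batch and expensive to play once. Local list decoding turns this game into a search problem with short answers, and an answer then replaces the random seed in an algorithm for a pointer function.
\end{abstract}

\section{Introduction}

In the model of \citet{Yao79}, Alice holds $x$, Bob holds $y$, and they exchange bits until $f(x,y)$ is determined. The least number of bits that suffices on every input is $D(f)$. Suppose that they receive $n$ unrelated inputs and want all $n$ values. Treating the inputs one at a time costs $nD(f)$ bits. The direct sum question asks how much can be saved by treating them together. In this paper protocols are deterministic, cost is measured in the worst case, and $f$ is a total Boolean function.

The known bounds are far apart. \citet{FKNN95} proved that each instance costs at least about $\sqrt{D(f)}$ bits. \citet{MS24} constructed functions for which each instance costs at most $(1-\epsilon)D(f)$ bits, for a small constant $\epsilon>0$. We close this gap up to logarithmic factors, by giving total functions with
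\[
  D(f^n)=O\bigl(n\sqrt{D(f)}\,\log^6 D(f)\bigr)
  \qquad\text{for all } n\ge D(f)^{41}.
\]

\subsection{Motivation}

\citet{KRW95} proposed direct sum and composition theorems as a route to lower bounds on circuit depth, and the question has since become a basic test of our understanding of deterministic protocols \citep{KN97}. Its strong form allows a saving of $O(1)$ bits per instance. This is the form refuted by \citet{MS24}. Its weak form asks only that
\begin{equation}\label{eq:weak}
  D(f^n)=\Omega(nD(f)),
\end{equation}
and was recently posed again by \citet[Question~7.1]{CKMS26}.

Behind both forms lies a quantitative question: what is the largest exponent $c$ such that the cost per instance is always at least about $D(f)^c$? The square root in the bound of \citet{FKNN95} enters when a cover by rectangles is converted into a protocol. It could have been an artefact of that proof, and the counterexample of \citet{MS24} is consistent with $c=1$. Our theorem shows that $c=1/2$.

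\subsection{Related Work}

\paragraph{Direct sums.}
For functions on $s$-bit inputs, \citet{FKNN95} proved $D(f^n)\ge n(\sqrt{D(f)/2}-\log s-O(1))$. They also gave a partial function whose cost drops from $\Theta(\log s)$ to $O(1)$ per instance. \citet{IR24} proved an XOR lemma in terms of rank. Together with an observation of Yang it gives $\Omega(n\sqrt{D(f)})$ even for the parity of the $n$ values, with no dependence on $s$. See \citet{Iyer25}, who extends the bound to other outer functions. To our knowledge, the constant factor of \citet{MS24} is the best published separation for total functions.

The picture differs for protocols that use randomness or an input distribution. There the amortised cost is governed by information complexity \citep{BR11}, which can be exponentially smaller than communication \citep{GKR16}. \citet{BM21} separate amortised zero-error communication from external information almost quadratically, using inputs that carry hints. Their protocols are efficient on average over a distribution, whereas ours must be efficient on every tuple of inputs.

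\paragraph{Ideas that we use.}
We follow \citet{MS24} in forcing the players through many rounds, although we do not use their interlacing operation. Choosing one codeword that is good for a whole batch goes back to \citet{FKNN95}. Our game is related to Braverman's hidden layers game, studied by \citet{GKR16ext}, and we analyse it by Lindeberg's replacement method \citep[see][]{Cha06}. The last layer of our function combines the pointer functions of \citet{GPW18} and \citet{ABBLSS17} with the cheat sheets of \citet{ABK16}. Our simulation lemma adapts \citet{RM99}, \citet{GPW18} and \citet{CKLM19}. The decoder in our certificates is a version of that of \citet{STV01}. The certificates are checked by linear queries to additive shares, as in the fully linear proofs of \citet{BBCGI19}, which \citet{LeGall26} has used to make quantum separations total. We also use sunflowers \citep{ER60} in the manner of \citet{Raz85}, and the correspondence between protocols and formulas of \citet{KW90}.

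\subsection{Overview of the Paper}

\paragraph{Organisation.}
Section~\ref{sec:model} fixes the model and states the result. Section~\ref{sec:construction} defines a function $f_k$. Section~\ref{sec:lower} shows that one instance costs about $k^2$ bits, using a simulation lemma proved in Appendix~\ref{app:simulation}. Section~\ref{sec:upper} shows that a batch costs about $k$ bits per instance and draws the consequences. The function has three layers.

The first is a \emph{game}. The players build a long string by taking turns, and each wants a private score to end above a threshold. In a batch, one Hadamard codeword per turn gains a little in every instance at once, so each instance costs only polylogarithmically many bits. A single instance costs polynomially many. The reason is that a short protocol is a shallow min--max formula, and such a formula cannot tell Alice's scores from the negation of Bob's.

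The second is a \emph{search problem}. A hidden path of length about $k^2$ must end somewhere, and the players look for its end. Every $k+1$ steps there is a hint that predicts where the path will be $k+1$ steps later. A winning play of the game allows the players to read the hint. If a hint misleads them, they walk these steps and arrive at a secret-shared certificate asserting that the hint was right. They then find one false statement in the certificate, and this also counts as an answer. The main difficulty is that a winning play is much longer than $k$ bits, while the answer must be short. Local list decoding supplies a short name for the play that misled them.

The third is a \emph{decision problem}. We take a pointer function that needs about $k^2$ deterministic queries, but only about $k$ queries given a random seed. An answer to the search problem is used as the seed. Since answers are short, we can arrange that each positive input has fewer than $k$ bad seeds. The definition of the function requires that none of them is an answer, and this can be checked within the budget.

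\paragraph{Discussion.}
We have not optimised the logarithmic factors or the number of instances. The square-root bound would allow about $\sqrt{D(f)}$ instances to be solved for the price of one, and we do not know whether this can happen. The theorem concerns total Boolean functions, and leaves open the conjectures of \citet{KRW95} about Karchmer--Wigderson relations.

\section{Two-Party Communication and the Direct Sum Conjecture}\label{sec:model}

All logarithms are binary. The \emph{measure} of a subset of a finite set is its probability under the uniform distribution.

\subsection{Two-Party Communication Complexity}

\begin{definition}
A \emph{protocol} is a binary tree. At each internal node one player chooses a child as a function of that player's input, and each leaf is labelled with an output. Its \emph{cost} is its depth. We write $D(f)$ for the least cost of a protocol computing $f$.
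\end{definition}

It is convenient to give the players access to a third input that neither of them sees.

\begin{definition}
A \emph{query protocol} for a function $F(x,y,z)$, where $z\in\bits^M$, is a protocol that may also contain nodes branching on a bit of $z$. We write $H(F)$ for the least depth of a query protocol computing $F$.

Let $\lambda$ be the least even integer with $\lambda\ge\max\{40,10\log(4M)\}$, and let $\IP$ be the inner product modulo $2$ on $\lambda$ bits. The \emph{lift} of $F$ is the two-party function
\[
  f\bigl((x,x_1,\dots,x_M),(y,y_1,\dots,y_M)\bigr)
  =F\bigl(x,y,(\IP(x_1,y_1),\dots,\IP(x_M,y_M))\bigr).
\]
\end{definition}

A query can be answered with $\lambda+1$ bits of communication. The converse is a simulation theorem in which the players have the additional inputs $x$ and $y$.

\begin{lemma}[Simulation Lemma]\label{lem:simulation}
If $f$ is the lift of $F$, then $H(F)=O(\lambda^3D(f))$.
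\end{lemma}

We will often use the following search.

\begin{observation}[Halving]\label{obs:halving}
Suppose that Alice holds integers $a_1,\dots,a_s$, Bob holds integers $b_1,\dots,b_s$, all have absolute value at most $K$, and $\sum_i(a_i+b_i)>0$. Then the players can find an $i$ with $a_i+b_i>0$ using $O(\log s\cdot\log(sK))$ bits. In particular, if each holds more than half of the elements of $[s]$, they can find a common element using $O(\log^2 s)$ bits.
\end{observation}

\begin{proof}
Split the indices into two halves, exchange the partial sums, and keep a half with positive sum. For the second claim take $a_i$ to be Alice's indicator minus one, and $b_i$ to be Bob's indicator.
\end{proof}

\subsection{Direct Sum in Deterministic Communication Complexity}

We write $f^n$ for the function that takes $n$ input pairs and returns the $n$ values of $f$, and $f^{\oplus n}$ for the parity of these values. The weak direct sum conjecture is the following.

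\begin{conjecture}\label{conj:weak}
There is a constant $c>0$ such that $D(f^n)\ge cnD(f)$ for every total Boolean function $f$ and every $n$.
\end{conjecture}

The best general lower bound is due to \citet{IR24} and Yang, as recorded in \citet[Section~1]{Iyer25}.

\begin{theorem}\label{thm:known}
If $f$ is a total Boolean function and $D(f)$ exceeds an absolute constant, then $D(f^n)\ge D(f^{\oplus n})=\Omega(n\sqrt{D(f)})$.
\end{theorem}

Our result matches it.

\begin{theorem}\label{thm:main}
For every sufficiently large power of two $k$ there is a total Boolean function $f_k$ such that
\[
  D(f_k)=\Omega\!\left(\frac{k^2}{\log^3k}\right)
  \qquad\text{and}\qquad
  D(f_k^n)=O(nk\log^4k)\quad\text{for all } n\ge k^{80}.
\]
In particular, $D(f_k^n)=O\bigl(n\sqrt{D(f_k)}\log^6D(f_k)\bigr)$ for all $n\ge D(f_k)^{41}$.
\end{theorem}

\section{The Counterexample}\label{sec:construction}

From now on $k$ is a sufficiently large power of two, and
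\[
  \theta=k^{40},\qquad n_0=\theta^2,\qquad T=8n_0\log n_0,\qquad
  Z=k^2,\qquad W=k^{330},\qquad \kappa=\log W .
\]

\subsection{Preliminary Definitions}

\paragraph{The game.}
A \emph{play} is a string $r\in\bits^{2T}$. Round $s\in[T]$ consists of Alice's bit $r_{2s-1}$ and Bob's bit $r_{2s}$. A \emph{labelling} for Alice is a tuple $\alpha$ of affine functions $\alpha_s:\F_2^{2s-2}\to\F_2$, one per round. A labelling for Bob is a tuple $\beta$ of affine functions $\beta_s:\F_2^{2s-1}\to\F_2$. The \emph{scores} are
\[
  A_\alpha(r)=\sum_{s=1}^T(-1)^{\alpha_s(r_1,\dots,r_{2s-2})+r_{2s-1}},
  \qquad
  B_\beta(r)=\sum_{s=1}^T(-1)^{\beta_s(r_1,\dots,r_{2s-1})+r_{2s}}.
\]
A player \emph{accepts} $r$ if that player's score is at least $\theta$.

\paragraph{Probes.}
A \emph{filter} is a map $\varphi:\bits^{2T}\to\bits^{8\log k}$ whose output bits are polynomials over $\F_2$ of degree at most $15\log k$. The dual of the Reed--Muller code of degree $d$ has minimum distance $2^{d+1}$. Hence a uniformly random filter takes independent uniform values at any $k^{15}$ distinct plays.

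A \emph{probe} is a pair $\sigma=(r,i)$, where $r$ is a play and $i\in\bits^{8\log k}$. We regard it as a bit string. It is \emph{open} for $(\alpha,\beta,\varphi)$ if both players accept $r$ and $\varphi(r)=i$.

\paragraph{Encoding probes.}
Identify the positions of a probe with distinct points $t\in\bits^m$, where $m=O(\log k)$. Let $\F$ be a field of prime order $p\in[k^9,2k^9]$, so that $p-1\ge mZ^4$. Put $V=p^m$. Let $C_\sigma:\F^m\to\F$ be the multilinear polynomial that equals $\sigma_t$ at each position $t$ and vanishes on the rest of $\bits^m$.

Let $\cL$ be the set of affine lines in $\F^m$, and let $N=|\cL|=V(V-1)/(p(p-1))$. A \emph{symbol} on a line $\ell$ is a function $\ell\to\F$ given by a univariate polynomial of degree at most $m$. The restriction of $C_\sigma$ to $\ell$ is a symbol, which we denote by $\sigma|\ell$. Let $\cC$ be the set of pairs $(\ell,P)$ with $P$ a symbol on $\ell$. Both $N$ and $|\cC|$ are $2^{O(\log^2k)}$.

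Distinct symbols on a line agree at no more than $m$ points. By the Schwartz--Zippel lemma, distinct probes $\sigma,\sigma'$ satisfy $\sigma|\ell=\sigma'|\ell$ for at most $Nm/p$ lines.

\paragraph{Hints.}
Put $\eta=|\cC|$ and $Q=8\eta\lceil\sqrt N\rceil$. Let $\Lambda$ be the set of $8Q$ integer points on the boundary of the square $[-Q,Q]^2$. It is closed under negation, and its points have Euclidean norm at least $Q$.

\begin{definition}
A \emph{hint} consists of a half $\ha=(\alpha,u)$ held by Alice and a half $\hb=(\beta,\varphi,v)$ held by Bob. Here $u=(u^1,\dots,u^\kappa)$ and $v=(v^1,\dots,v^\kappa)$, with all $u^j,v^j\in\Lambda^{\cC}$.

A \emph{key} is a string $w\in\bits^\kappa$. The \emph{noise} for $w$ consists of the vectors $e^j=u^j-(-1)^{w_j}v^j$. We say that $u$ is \emph{$w$-close} to $v$ if $\sum_j\|e^j\|_2^2\le Z\eta^2N$.
\end{definition}

To \emph{read} a hint at a public probe $\sigma$, the players do the following for each $j\in[\kappa]$. Fix a Hadamard matrix of order between $N$ and $2N$, and index $N$ of its columns by $\cL$. Alice names a component $h\in\{1,2\}$ and a row or negated row $(s_\ell)_{\ell\in\cL}$ such that
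\[
  \sum_\ell s_\ell\,u^j(\ell,\sigma|\ell)_h\ge Q\sqrt{N/2}\ge5\eta N .
\]
Such a choice exists: averaged over the rows and summed over $h$, the square of the left side is $\sum_\ell\|u^j(\ell,\sigma|\ell)\|^2\ge Q^2N$. Bob computes the same sum for $v^j$. He answers $0$ if it is positive and $1$ otherwise.

The $\kappa$ answers form the \emph{reading}, which costs $O(\log^3k)$ bits. If its $j$th bit differs from that of a key $w$, then the noise for $w$ satisfies
\begin{equation}\label{eq:wrong}
  \sum_\ell s_\ell\,e^j(\ell,\sigma|\ell)_h\ge5\eta N .
\end{equation}

\subsection{Certificates}

A certificate is meant to show that every open probe gives the reading $w$. It has one part for each $j\in[\kappa]$. We describe one part and write $e$ for $e^j$.

Fix three Boolean circuits of fan-in two, size $2^{O(\log^2k)}$ and depth polylogarithmic in $k$. All three take a probe $\sigma=(r,i)$ as input.
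\begin{itemize}
\item \emph{Alice's circuit} also takes $\alpha$, and decides whether Alice accepts $r$.
\item \emph{Bob's circuit} also takes $\beta$ and $\varphi$, and decides whether Bob accepts $r$ and $\varphi(r)=i$.
\item The \emph{encoder} outputs, for every line $\ell$, an $O(\log^2k)$-bit description of $\sigma|\ell$.
\end{itemize}
Such circuits exist because only products of $O(\log k)$ bits, iterated sums and comparisons are needed.

A \emph{name} is a pair $\nu=(\xi_0,c)\in\F^m\times\F$. It should be thought of as the guess $C_\sigma(\xi_0)=c$. A \emph{certificate} is an integer vector with the following entries in each part.
\begin{itemize}
\item Entries $E(\ell,P)$ for $(\ell,P)\in\cC$, and $R(\ell)$ for $\ell\in\cL$. These record where the noise is large.
\item For each name $\nu$, an entry $\hat\sigma_\nu(t)$ for each position $t$. These spell the probe decoded from $\nu$.
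\item For each name $\nu$, entries $Y_\nu(t,\ell,b)$ for positions $t$, lines $\ell\ni t$ and $b\in\bits$, and entries $G_\nu(\ell)$ for $\ell\in\cL$.
\item For each name $\nu$, a \emph{claimed value} for every gate of the three circuits. The claimed values of the probe inputs are the entries $\hat\sigma_\nu(t)$.
\end{itemize}

We use two families of linear forms in the entries $E$. Let $\nu=(\xi_0,c)$ and $c'\in\F$. For $\xi\ne\xi_0$, let $\ell$ be the line through $\xi_0$ and $\xi$, and define the net vote for the value $c'$ at $\xi$ by
\[
  S_\nu(\xi,c')=
  \sum_{P:\,P(\xi_0)=c,\ P(\xi)=c'}E(\ell,P)
  \;-\sum_{P:\,P(\xi_0)=c,\ P(\xi)\ne c'}E(\ell,P).
\]
Put $S_\nu(\xi_0,c')=0$. For a position $t$ and a symbol $P$ on a line $\ell\ni t$, put
\[
  \fit_\nu(t,\ell,P)=\sum_{\xi\in\ell\setminus\{t\}}S_\nu(\xi,P(\xi)).
\]

\begin{definition}\label{def:constraints}
Given a hint and a key $w$, the \emph{constraints} on a certificate are the following. Each inequality or implication, for each part and each choice of its free indices, is a separate constraint.
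\begin{enumerate}
\item[(C1)] $E(\ell,P)\ge0$; \quad $\sum_PE(\ell,P)\le Z^2$; \quad $\sum_\ell R(\ell)\le\eta N$.
\item[(C2)] $\pm e(\ell,P)_h\le\eta+Z\eta\,E(\ell,P)+R(\ell)$.
\item[(C3)] $\fit_\nu(t,\ell,P)\le Y_\nu(t,\ell,P(t))$, for symbols with $P(t)\in\bits$.
\item[(C4)] If $\hat\sigma_\nu(t)\ne b$, then $\sum_{\ell\ni t}Y_\nu(t,\ell,b)\le(V-1)/Z$.
\item[(C5)] The claimed values of a gate and of its predecessors are bits consistent with the gate. The claimed value of an input from $\alpha$, $\beta$ or $\varphi$ is the true one.
\item[(C6)] If the claimed outputs of the encoder for $\nu$ and $\ell$ describe $P$, then $G_\nu(\ell)=E(\ell,P)$.
\item[(C7)] For the name $\nu$, the claimed output of Alice's circuit is $0$, or that of Bob's circuit is $0$, or $\sum_\ell G_\nu(\ell)<3N/Z$.
\end{enumerate}
A hint is \emph{sound for $w$} if some certificate with entries of absolute value at most $Q^2$ satisfies all the constraints.
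\end{definition}

There are $2^{O(\log^2k)}$ entries and constraints.

\begin{lemma}[Trap Lemma]\label{lem:traps}
Suppose that $u$ is $w$-close to $v$. There is a set of at most $k^7$ probes, called \emph{traps} and depending only on $u,v,w$, with the following property. If no trap is open for $(\alpha,\beta,\varphi)$, then the hint $((\alpha,u),(\beta,\varphi,v))$ is sound for $w$.
\end{lemma}

\begin{proof}
We treat each part separately. Put $n_\ell=(\sum_P\|e(\ell,P)\|^2)^{1/2}$, so that $\sum_\ell n_\ell^2\le Z\eta^2N$. If $n_\ell>Z\eta$, set $R(\ell)=\lfloor n_\ell\rfloor$ and $E(\ell,\cdot)=0$. Otherwise set $R(\ell)=0$, and let $E(\ell,P)$ be the indicator of $\|e(\ell,P)\|>\eta$. Then (C2) holds and each line has at most $Z^2$ symbols with $E=1$. Also $\sum_\ell R(\ell)\le\sum_\ell n_\ell^2/(Z\eta)\le\eta N$, so (C1) holds.

Call $\sigma$ a trap for this part if $\sum_\ell E(\ell,\sigma|\ell)\ge3N/Z$. If there were $Z^3$ traps, inclusion--exclusion would give
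\[
  \sum_{\ell,P}E(\ell,P)\ge Z^3\cdot\frac{3N}{Z}-\frac{Z^6}{2}\cdot\frac{Nm}{p}>Z^2N,
\]
contradicting (C1). The total number of traps is therefore at most $\kappa Z^3\le k^7$.

Set $Y_\nu(t,\ell,b)=\max\{\fit_\nu(t,\ell,P):P(t)=b\}$, which gives (C3). Every vote is at most $Z^2$, and $S_\nu(\xi,c')+S_\nu(\xi,c'')\le0$ whenever $c'\ne c''$. Two symbols that differ at $t$ agree at no more than $m$ points, so
\[
  Y_\nu(t,\ell,0)+Y_\nu(t,\ell,1)\le2mZ^2 .
\]
There are $(V-1)/(p-1)$ lines through $t$. Hence at least one $b\in\bits$ satisfies
\[
  \sum_{\ell\ni t}Y_\nu(t,\ell,b)\le\frac{mZ^2(V-1)}{p-1}\le\frac{V-1}{Z}.
\]
Set $\hat\sigma_\nu(t)=1-b$ for such a $b$. This gives (C4).

Now $\hat\sigma_\nu$ is a probe. Fill in the true values of the circuits on this probe, and set $G_\nu(\ell)=E(\ell,\hat\sigma_\nu|\ell)$. This gives (C5) and (C6). If $\hat\sigma_\nu$ is not a trap, the third clause of (C7) holds. If it is a trap, then it is not open, and one of the first two clauses holds. All entries have absolute value at most $Q^2$.
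\end{proof}

Certificates will be secret-shared. A \emph{share} is a vector with the same index set as a certificate and with entries in $\{1,\dots,\Delta\}$, where $\Delta$ is $100Q^2$ times the number of entries. Two shares represent the certificate obtained by subtracting Bob's share from Alice's.

The players can evaluate any public linear form in the certificate and the noise with $O(\log^2k)$ bits, provided that its coefficients are integers of size $2^{O(\log^2k)}$. In particular they can test any one constraint with $O(\log^4k)$ bits.

\subsection{The Construction}

We define a function $F_k(x,y,z)$. The string $z$ is divided into variables over small alphabets. Each variable is decoded from $O(\log k)$ bits by a fixed surjection, so that every string is a legal input.

\paragraph{The hidden path.}
Consider layers $0,1,\dots,k(k+1)$. Layer $0$ contains a single node, the \emph{root}. Every other layer contains $W$ nodes, indexed by keys. The nodes in layers divisible by $k+1$ are \emph{checkpoints}.

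For every checkpoint, Alice's input $x$ contains a half of a hint and a share, and so does Bob's input $y$. For every node outside the last layer, $z$ contains a \emph{pointer}. It is either $\bot$ or a node of the next layer, and the root's pointer is never $\bot$. A node is \emph{active} if it has a pointer different from $\bot$. Thus the root is active and the last layer is inactive.

\begin{definition}
There are two kinds of \emph{fault}.
\begin{itemize}
\item A \emph{break} is specified by a node $g$ outside the last layer. It is \emph{present} if $g$ is active and points to an inactive node.
\item A \emph{flaw} is specified by checkpoints $g$ and $g'$, with $g'$ exactly $k+1$ layers after $g$, and by the index of a constraint. It is \emph{present} if $g$ and $g'$ are active and the constraint fails for the hint at $g$, the key indexing $g'$, and the certificate shared at $g'$.
\end{itemize}
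\end{definition}

Let $\Omega$ be the set of faults. It has size $2^{O(\log^2k)}$. Whether a given fault is present can be decided with $O(\log k)$ queries and $O(\log^4k)$ bits.

\begin{lemma}\label{lem:disperser}
There are sets $\Gamma(o)\subseteq[k]$, one for each $o\in\Omega$ and each of size $O(\log^2k)$, with the following property. For every $I\subseteq[k]$ with $|I|\le k/2$, fewer than $k$ faults satisfy $\Gamma(o)\subseteq I$.
\end{lemma}

\begin{proof}
Form each $\Gamma(o)$ from $d=\lceil\log|\Omega|\rceil+2$ independent uniform samples. The property fails with probability at most $2^k|\Omega|^k2^{-dk}<1$.
\end{proof}

\paragraph{The table.}
The string $z$ also contains a table with $k$ columns of $k$ \emph{cells} each. A cell holds $\blank$, $\killed$, or a \emph{tag} in $[k^2]$. For every column $j$, tag $\chi$ and column $j'\ne j$, it contains a \emph{reference} $\pi(j,\chi,j')\in[k]$.

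\begin{definition}\label{def:F}
Column $j$ is \emph{special with tag $\chi$} if the following hold, where $I$ is the set of its blank rows.
\begin{enumerate}
\item[(S1)] $|I|\le k/2$, and every other cell of the column holds $\chi$.
\item[(S2)] For every $j'\ne j$, the cell in row $\pi(j,\chi,j')$ of column $j'$ holds $\killed$.
\item[(S3)] No fault $o$ with $\Gamma(o)\subseteq I$ is present.
\end{enumerate}
We set $F_k(x,y,z)=1$ if some column is special with some tag, and $F_k(x,y,z)=0$ otherwise. The function $f_k$ is the lift of $F_k$.
\end{definition}

No promise is made about any part of the input, so $f_k$ is total. The length of $z$ is polynomial in $k$, and therefore $\lambda=O(\log k)$.

\section{Lower Bound Proof}\label{sec:lower}

We show that $H(F_k)\ge k^2/2$. The core lemmas show that $k$ bits of communication leave the key of a hint undetermined. An adversary then uses them to make the protocol spend $k$ steps on each checkpoint.

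\subsection{Core Lemmas}

\begin{lemma}[Game Lemma]\label{lem:game}
Let $X$ and $Y$ be sets of labellings for Alice and Bob, each of measure at least $1-1/T$. No protocol of cost at most $k^8$ outputs a play accepted by both players on every input in $X\times Y$.
\end{lemma}

\begin{proof}
Suppose that there is such a protocol, and put $\rho=k^8$. Remove the nodes reached by no input in $X\times Y$, and contract nodes with only one child. Let $\cP$ be the set of plays labelling the leaves, so that $|\cP|\le2^\rho$. For $\zeta\in\mathbb{R}^{\cP}$, define $\val(\zeta)$ by placing $\zeta_r$ at each leaf labelled $r$, taking maxima at Alice's nodes, and taking minima at Bob's nodes.

Let $\alpha\in X$. If Alice follows the protocol, then whichever children are taken at Bob's nodes, the resulting leaf is reached by $(\alpha,\beta)$ for some $\beta\in Y$. Hence $\val(A_\alpha)\ge\theta$. In the same way $\val(-B_\beta)\le-\theta$ for $\beta\in Y$. Scores lie in $[-T,T]$, so for uniformly random labellings
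\begin{equation}\label{eq:gap}
  \Ex\val(A_\alpha)-\Ex\val(-B_\beta)\ge2\theta-4 .
\end{equation}
We show that the two expectations are in fact much closer.

\emph{Matching two moments.}
After each prefix, call \emph{heavy} the next bit that is taken by more plays of $\cP$, breaking ties arbitrarily. The other bit at least halves the number of consistent plays. So a play of $\cP$ has at most $\rho$ bits that are not heavy. Call round $s$ \emph{regular} for $r$ if both of its bits are heavy.

Define random vectors $a_s,b_s\in\mathbb{R}^{\cP}$ as follows. If round $s$ is regular for $r$, then $a_s(r)$ is the $s$th term of $A_\alpha(r)$ and $b_s(r)$ is the $s$th term of $-B_\beta(r)$. Otherwise both are $0$. Then $\sum_sa_s$ and $\sum_sb_s$ are within $\rho$ of $A_\alpha$ and $-B_\beta$ in the maximum norm.

Take $\alpha$ and $\beta$ independent. Then the $2T$ vectors are independent and have mean zero. Suppose that round $s$ is regular for both $r$ and $r'$. If the two plays agree before round $s$, they also agree during it, and $\Ex\,a_s(r)a_s(r')=\Ex\,b_s(r)b_s(r')=1$. Otherwise both expectations are $0$, because a random affine function is pairwise independent. Thus $a_s$ and $b_s$ have the same first and second moments.

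\emph{Smoothing.}
Put $\gamma=4\rho/\theta$. Replace each maximum by $\gamma^{-1}\ln(e^{\gamma g_0}+e^{\gamma g_1})$, and each minimum by the same expression with $-\gamma$ in place of $\gamma$. The resulting function $\psi$ is within $\rho/\gamma$ of $\val$.

We claim that along any direction of maximum norm at most $1$, a smoothed subformula $g$ of depth $d$ satisfies
\[
  |g'|\le1,\qquad|g''|\le\gamma d,\qquad|g'''|\le3\gamma^2d^2 .
\]
This is clear at a leaf. At a smoothed maximum of $g_0$ and $g_1$, put $\mu=e^{\gamma g_0}/(e^{\gamma g_0}+e^{\gamma g_1})$ and $\delta=g_0-g_1$. Then
\begin{align*}
  g'&=\mu g_0'+(1-\mu)g_1',\\
  g''&=\mu g_0''+(1-\mu)g_1''+\gamma\mu(1-\mu)(\delta')^2,\\
  g'''&=\mu g_0'''+(1-\mu)g_1'''+3\gamma\mu(1-\mu)\delta'\delta''
        +\gamma^2\mu(1-\mu)(1-2\mu)(\delta')^3 .
\end{align*}
By induction $|\delta'|\le2$ and $|\delta''|\le2\gamma(d-1)$. Since $\mu(1-\mu)\le1/4$, the first two bounds follow, and $|g'''|\le\gamma^2(3(d-1)^2+3(d-1)+2)\le3\gamma^2d^2$. Minima are symmetric.

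\emph{Replacement.}
Replace $a_1,\dots,a_T$ by $b_1,\dots,b_T$ one at a time in $\Ex\,\psi(\sum_sa_s)$. At each step, expand $\psi$ to second order around the sum of the other terms. The terms of order at most two have equal expectations, and each of the two remainders is at most $\gamma^2\rho^2/2$. As $\val$ is $1$-Lipschitz in the maximum norm, the left side of \eqref{eq:gap} is at most
\[
  2\rho+\frac{2\rho}{\gamma}+T\gamma^2\rho^2
  =2\rho+\frac\theta2+128\rho^4\log n_0<\theta .
\]
This contradicts \eqref{eq:gap}.
\end{proof}

\begin{lemma}\label{lem:concentration}
Let $w$ be a key, and let $U\subseteq(\Lambda^{\cC})^\kappa$ have measure at least $2^{-3k}$. For all but a $2^{-3k}$ fraction of the vectors $v$, some $u\in U$ is $w$-close to $v$.
\end{lemma}

\begin{proof}
We use the following consequence of the transportation inequality of \citet{Tal96}. Two sets of standard Gaussian measures $\mu_1$ and $\mu_2$ are at Euclidean distance at most $\sqrt{2\ln(1/\mu_1)}+\sqrt{2\ln(1/\mu_2)}$.

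Number the points of $\Lambda$ in cyclic order. Send a real number $\zeta$ to the point numbered $\lfloor8Q\Phi(\zeta)\rfloor$, where $\Phi$ is the Gaussian distribution function. This maps the Gaussian measure to the uniform one, and the images of $\zeta$ and $\zeta'$ are at distance at most $4Q|\zeta-\zeta'|+1$. Apply this map to every coordinate. It follows that any two subsets of $(\Lambda^{\cC})^\kappa$ of measure at least $2^{-3k}$ contain points at distance at most $20Q\sqrt k+\sqrt{\kappa|\cC|}$.

Since $Q\le16\eta\sqrt N$, the square of this distance is $O(k\eta^2N)$, which is less than $Z\eta^2N$. Negating the blocks $v^j$ with $w_j=1$ preserves measure. So the exceptional vectors $v$ have measure less than $2^{-3k}$.
\end{proof}

\begin{lemma}\label{lem:cores}
Let $\cK$ be a finite family of sets of size at most $J$, and let $L\ge1$. There is a family of at most $(LJ)^J$ sets, called \emph{cores}, such that every member of $\cK$ contains a core. Moreover, each core $C$ either belongs to $\cK$, or is contained in $L$ members of $\cK$ that are pairwise disjoint outside $C$.
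\end{lemma}

\begin{proof}
We may assume that $\cK$ is nonempty. Grow a tree of sets from the root $\varnothing$. A set $C$ is a leaf if it satisfies the last condition of the lemma. Otherwise, take a maximal collection of members containing $C$ that are pairwise disjoint outside $C$. Together they have at most $LJ$ elements outside $C$, and every member containing $C$ contains one of these elements. The children of $C$ are obtained by adding one of them. The tree has depth at most $J$, and we take its leaves as the cores.
\end{proof}

For a leaf $\tau$ of a protocol on $\cA\times\cB$, let $\cA_\tau$ be the set of Alice's inputs consistent with her messages on the way to $\tau$. Define $\cB_\tau$ likewise.

\begin{lemma}[Hint Lemma]\label{lem:hint}
Let $\cA$ and $\cB$ be sets of Alice's and Bob's halves of a hint, each of measure at least $1-T^{-2}$. Consider a protocol of cost at most $k$ on $\cA\times\cB$. Suppose that at most $W/10$ keys are \emph{forbidden} for each pair $(\tau,\ha)$ with $\ha\in\cA_\tau$, and likewise for each pair $(\tau,\hb)$ with $\hb\in\cB_\tau$.

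Then there are a leaf $\tau$, a hint $(\ha,\hb)\in\cA_\tau\times\cB_\tau$ and a key $w$ such that the hint is sound for $w$, and $w$ is forbidden for neither $(\tau,\ha)$ nor $(\tau,\hb)$.
\end{lemma}

\begin{proof}
We assume that the conclusion fails and construct a protocol contradicting Lemma~\ref{lem:game}. Put $J=k^7$ and $L=k^8$.

\emph{Choosing Alice's vectors.}
Let $U(\alpha,\tau)=\{u:(\alpha,u)\in\cA_\tau\}$. For all but a $2T^{-2}$ fraction of the labellings $\alpha$, more than half of the vectors $u$ satisfy $(\alpha,u)\in\cA$. We consider only such $\alpha$. The sets $U(\alpha,\tau)$ of measure less than $2^{-k-1}$ have a union of measure less than $1/2$. So we can choose $u_\alpha$ with $(\alpha,u_\alpha)\in\cA$ such that every $U(\alpha,\tau)$ containing $u_\alpha$ has measure at least $2^{-k-1}$.

Let $U(\alpha,\tau,w)$ consist of those $u\in U(\alpha,\tau)$ for which $w$ is not forbidden for $(\tau,(\alpha,u))$. Call $w$ \emph{available} for $(\alpha,\tau)$ if this set has measure at least $2^{-k-2}$. If $u_\alpha\in U(\alpha,\tau)$, then by Markov's inequality at least $4W/5$ keys are available.

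\emph{Fixing Bob's vector.}
Call $\alpha$ \emph{good} for $v$ if, for every $\tau$ and every available $w$, some $u\in U(\alpha,\tau,w)$ is $w$-close to $v$. By Lemma~\ref{lem:concentration}, a fixed $\alpha$ fails to be good for a random $v$ with probability at most $2^kW2^{-3k}\le2^{-k}$. By Markov's inequality we can fix $v$ so that both of the following hold.
\begin{itemize}
\item The set $X$ of good labellings has measure at least $1-3T^{-2}$.
\item The pairs $(\beta,\varphi)$ with $(\beta,\varphi,v)\in\cB$ have measure at least $1-4T^{-2}$.
\end{itemize}
For each $\alpha\in X$, each $\tau$ and each available $w$, choose a vector $u(\alpha,\tau,w)\in U(\alpha,\tau,w)$ that is $w$-close to $v$. Let $K(\alpha,\tau,w)$ be the set of its traps $(r,i)$ such that $\alpha$ accepts $r$. Let $\bar K(\alpha,\tau,w)$ be the set of plays occurring in these traps. By Lemma~\ref{lem:traps} both sets have size at most $J$.

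\emph{Fixing Bob's filter.}
For each pair $(\tau,w)$, apply Lemma~\ref{lem:cores} to the sets $\bar K(\alpha,\tau,w)$ as $\alpha$ varies. Say that a filter $\varphi$ \emph{clears} a core $C$ for $(\tau,w)$ if there is an $\alpha'\in X$, with $w$ available for $(\alpha',\tau)$, such that
\begin{equation}\label{eq:clear}
  \varphi(r)\ne i\qquad\text{for every }(r,i)\in K(\alpha',\tau,w)\text{ with }r\notin C .
\end{equation}
If $C$ is itself one of the sets $\bar K(\alpha',\tau,w)$, then every filter clears it. Otherwise there are $L$ candidates $\alpha'$ whose sets are pairwise disjoint outside $C$. A random filter violates \eqref{eq:clear} for one candidate with probability at most $J/k^8\le1/2$. These events are independent, since they concern disjoint sets of plays, at most $LJ=k^{15}$ in total.

Hence a random filter clears all the cores except with probability $2^kW(LJ)^J2^{-L}\le2^{-k}$. Fix a filter $\varphi$ that clears all the cores and for which $Y=\{\beta:(\beta,\varphi,v)\in\cB\}$ has measure at least $1-16T^{-2}$.

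\emph{A protocol for the game.}
Given $(\alpha,\beta)\in X\times Y$, the players run the given protocol on $(\alpha,u_\alpha)$ and $\hb=(\beta,\varphi,v)$, and reach a leaf $\tau$. By halving, they find a key $w$ that is available for $(\alpha,\tau)$ and not forbidden for $(\tau,\hb)$. Alice names a core $C$ for $(\tau,w)$ that is contained in $\bar K(\alpha,\tau,w)$. She accepts every play of $C$.

We claim that Bob accepts some play of $C$. Suppose not. Take $\alpha'$ as in \eqref{eq:clear}, and put $\ha=(\alpha',u(\alpha',\tau,w))\in\cA_\tau$. Consider a trap $(r,i)$ of the hint $(\ha,\hb)$ for the key $w$. Either $\alpha'$ does not accept $r$, or $r\in C$ and $\beta$ does not accept $r$, or $\varphi(r)\ne i$. So no trap is open, and the hint is sound for $w$ by Lemma~\ref{lem:traps}. The key is forbidden for neither half. This is the conclusion that we assumed to fail.

Bob names such a play. The total cost is at most $k+O(\log^2k)+J\log(LJ)+\log J+2\le k^8$, and $X$ and $Y$ have measure at least $1-1/T$. This contradicts Lemma~\ref{lem:game}.
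\end{proof}

\subsection{Inductive Proof of the Lower Bound}

\begin{theorem}\label{thm:lower}
$H(F_k)\ge k^2/2$.
\end{theorem}

\begin{proof}
Consider a query protocol of depth less than $k^2/2$. We find a leaf that is reached by both a $0$-input and a $1$-input.

\paragraph{Answering queries.}
A variable of $z$ is \emph{touched} when one of its bits is first queried. The adversary then fixes its whole value, if it has not already done so, by the following rules.
\begin{itemize}
\item The first $k/2$ cells touched in a column are $\blank$, and later ones are $\killed$. References are fixed to $1$.
\item The adversary keeps a path starting at the root. The pointer of its last node is untouched, and its other pointers are fixed along the path. When the last pointer is touched, it is fixed to the first node of the next layer whose pointer is untouched, and the path grows by one node. Any other unfixed pointer is fixed to $\bot$.
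\end{itemize}
At a leaf of the protocol, some column has fewer than $k/2$ touched cells. Take the first such column, and let $I$ be the set of its touched rows. Call a fault $o$ \emph{listed} at this leaf if $\Gamma(o)\subseteq I$. By Lemma~\ref{lem:disperser}, fewer than $k$ faults are listed.

\paragraph{The invariant.}
The adversary works in phases of $k$ protocol steps. Put $\epsilon=T^{-2}/2$. At the start of phase $i=0,1,\dots$, it has sets $X$ and $Y$ of inputs for Alice and Bob such that the following hold.
\begin{enumerate}
\item[(I1)] All of $X\times Y$ reaches the current node of the protocol, given the answers so far. The path passes through checkpoints $g_0,\dots,g_i$ and ends at $g_i$.
\item[(I2)] The hints at $g_0,\dots,g_{i-1}$ and the shares at $g_0,\dots,g_i$ are constant on $X\times Y$. No constraint fails for any pair $(g_h,g_{h+1})$ with $h<i$.
\item[(I3)] Among the inputs with these constant parts, each of $X$ and $Y$ has measure at least $2^{-3ki}$.
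\item[(I4)] For a uniform element of $X$, the half of the hint at $g_i$ is within $\epsilon$ of uniform in total variation. The same holds for $Y$.
\end{enumerate}
For $i=0$, fix the shares at the root arbitrarily and take all remaining inputs.

\paragraph{One phase.}
Continue the protocol for $k$ steps, or until it ends. The answers to queries are determined by the history, so this is a communication protocol of cost at most $k$ on $X\times Y$. Let $\tau$ range over its leaves. The path grows by at most $k$ nodes, so it does not reach the next checkpoint layer.

Let $X_{\tau,\ha}$ be the set of inputs in $X$ that are consistent with $\tau$ and have half $\ha$ at $g_i$. Call this set \emph{large} if it has measure at least $2^{-3ki-2k}$ among the inputs with the same constant parts and with half $\ha$ at $g_i$. For each $\tau$, the sets that are not large contain at most a $2^{-2k}$ fraction of $X$. So all but a $2^{-k}$ fraction of the inputs in $X$ lie only in large sets.

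Let $\cA$ be the set of halves at $g_i$ of these inputs, and choose one such input to represent each $\ha\in\cA$. By (I4), $\cA$ has measure at least $1-2^{-k}-\epsilon\ge1-T^{-2}$. Define $Y_{\tau,\hb}$ and $\cB$ in the same way. Running the phase on representatives gives a protocol on $\cA\times\cB$. In it, $X_{\tau,\ha}$ is large whenever $\ha\in\cA_\tau$, and likewise for Bob.

We identify keys with the nodes of the next checkpoint layer. The \emph{block} of such a node is the pair consisting of a player's share and half there. Forbid $w$ for $(\tau,\ha)$ in any of the following cases.
\begin{itemize}
\item For a uniform element of $X_{\tau,\ha}$, the block of $w$ is more than $\epsilon/100$ from uniform.
\item The pointer of $w$ has been touched.
\item The whole protocol ends at $\tau$, and the break at $w$ is listed.
\end{itemize}
The set $X_{\tau,\ha}$ has entropy deficiency at most $4k^2$. By subadditivity of entropy and Pinsker's inequality, the first case applies to $O(k^2T^4)$ keys. The other two cases apply to at most $k^2+k$ keys. As $T\le k^{81}$, fewer than $W/10$ keys are forbidden. Forbid keys for $(\tau,\hb)$ in the same way.

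Lemma~\ref{lem:hint} now gives $\tau,\ha,\hb$ and $w$. Move to $\tau$, and extend the path through nodes with untouched pointers until it reaches $g_{i+1}=w$.

It remains to write the certificate at $w$. Call a value of Alice's share at $w$ \emph{typical} if its probability in $X_{\tau,\ha}$ is at least half the uniform one and if, conditioned on it, her half at $w$ is within $\epsilon$ of uniform. The block of $w$ is within $\epsilon/100$ of uniform. By Markov's inequality, at least $0.9$ of the values are therefore typical. The same holds for Bob.

The hint $(\ha,\hb)$ is sound for $w$, so take a certificate with entries of absolute value at most $Q^2$ that satisfies all the constraints. By the choice of $\Delta$, subtracting it from a random share gives a share with probability at least $0.99$. Hence there are typical shares for the two players whose difference is this certificate. Restrict $X_{\tau,\ha}$ and $Y_{\tau,\hb}$ to these shares. The resulting sets have measure at least $2^{-3ki-2k-1}$ among the inputs with the new constant parts, and they satisfy (I1)--(I4) for $i+1$.

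\paragraph{The two inputs.}
The protocol ends during one of the first $k/2$ phases. Complete that phase, and let $g$ be the checkpoint at the end of the path. It is not in the last layer. Choose any $(x,y)\in X\times Y$. Give $g$ a pointer other than $\bot$, and set all remaining unfixed pointers to $\bot$.

The active nodes are now exactly those on the path. By (I2) no flaw is present. The only break present is at $g$, and it is not listed. So no listed fault is present.

We complete the table in two ways. In the first, all untouched cells are $\blank$. No cell holds a tag, so $F_k=0$.

In the second, let $j$ be the column used to define $I$. Its touched cells are all blank. There are $k^2$ tags, so there is a tag $\chi$ for which no reference $\pi(j,\chi,\cdot)$ has been touched. Write $\chi$ in all untouched cells of column $j$. Every other column either contains $\killed$ already or has an untouched cell, which we set to $\killed$. Point the references $\pi(j,\chi,\cdot)$ at these cells. Then (S1) and (S2) hold, and (S3) holds because no listed fault is present. So $F_k=1$.

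Both inputs reach the same leaf, and the protocol is wrong on one of them.
\end{proof}

\section{Upper Bound Proof and Refutation of the Conjecture}\label{sec:upper}

\subsection{Upper Bound for the Direct Sum of the Counterexample}

The next lemma is the only place where instances interact.

\begin{lemma}[Batch Lemma]\label{lem:batch}
Given any $n_0$ pairs of labellings, the players can find for each pair a play accepted by both, using $O(n_0\log^2k)$ bits in total.
\end{lemma}

\begin{proof}
Index the instances by $\iota\in\F_2^{\log n_0}$, and build all the plays together. On each turn the mover sends a vector $\xi\in\F_2^{\log n_0}$ and a bit $c$, and the next bit of play $\iota$ is $\langle\xi,\iota\rangle+c$. The total cost is $2T(\log n_0+1)=O(n_0\log^2k)$.

We describe Alice's choices. Bob's are symmetric. Give instance $\iota$ the weight $\omega_\iota=\exp(-a_\iota/(2\theta))$, where $a_\iota$ is her score so far, and let $\Psi=\sum_\iota\omega_\iota$. Let $s_\iota=\pm1$ be the change in $a_\iota$ if her next bit is $0$. By Parseval's identity and the Cauchy--Schwarz inequality,
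\[
  \Ex_\xi\Bigl(\sum_\iota\omega_\iota s_\iota(-1)^{\langle\xi,\iota\rangle}\Bigr)^2
  =\sum_\iota\omega_\iota^2\ge\frac{\Psi^2}{\theta^2}.
\]
So she can choose $\xi$ and $c$ such that the changes $\delta_\iota=\pm1$ in her scores satisfy $\sum_\iota\omega_\iota\delta_\iota\ge\Psi/\theta$. Since $e^{-\zeta}\le1-\zeta+\zeta^2$ for $|\zeta|\le1$, the new total weight is at most
\[
  \Psi\Bigl(1-\frac1{2\theta^2}+\frac1{4\theta^2}\Bigr)=\Psi\Bigl(1-\frac1{4n_0}\Bigr).
\]
Bob's turns do not change her scores. After $T$ rounds, $\Psi\le n_0e^{-T/(4n_0)}\le1/n_0$. Every one of her scores is then at least $2\theta\ln n_0\ge\theta$.
\end{proof}

\begin{lemma}[Exposure Lemma]\label{lem:expose}
Suppose that the players hold a hint and arbitrary shares of a certificate. Suppose that they have read the hint at an open probe $\sigma$, and that $w$ is a public key different from the reading. Then they can find a constraint that fails for $w$, using polylogarithmically many bits in $k$.
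\end{lemma}

\begin{proof}
Work in a part $j$ where the reading differs from $w$. Whenever we invoke a single constraint, the players test it and stop if it fails. Whenever we invoke a nonnegative integer combination of linear constraints, they test the combined inequality. If it fails, they find a failing constraint by halving. All combinations have $2^{O(\log^2k)}$ terms, with coefficients of that size. We show that the players must stop during the following four steps.

\emph{Step 1: the probe meets the noise.}
Sum (C2) over the pairs $(\ell,\sigma|\ell)$, with the signs $s_\ell$ and the component $h$ used in the reading. With \eqref{eq:wrong} and (C1) this gives $5\eta N\le2\eta N+Z\eta\sum_\ell E(\ell,\sigma|\ell)$. That is,
\begin{equation}\label{eq:heavy}
  \sum_\ell E(\ell,\sigma|\ell)\ge\frac{3N}{Z}.
\end{equation}

\emph{Step 2: the probe has a name.}
For $\xi_0\in\F^m$, put $\nu(\xi_0)=(\xi_0,C_\sigma(\xi_0))$, and consider
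\[
  \sum_{\xi_0}\sum_\xi S_{\nu(\xi_0)}(\xi,C_\sigma(\xi)).
\]
The coefficient of $E(\ell,\sigma|\ell)$ in this sum is $p(p-1)$. Any other symbol $P$ on $\ell$ agrees with $C_\sigma$ at no more than $m$ points $\xi_0$, so the coefficient of $E(\ell,P)$ is at least $-m(p-1)$. By (C1) and \eqref{eq:heavy}, the sum is at least
\[
  Np(p-1)\Bigl(\frac3Z-\frac{mZ^2}{p}\Bigr)>\frac{2V(V-1)}{Z}.
\]
By halving over $\xi_0$, the players find a name $\nu$ with
\begin{equation}\label{eq:named}
  \sum_\xi S_\nu(\xi,C_\sigma(\xi))>\frac{2(V-1)}{Z}.
\end{equation}

\emph{Step 3: the certificate misspells the probe.}
Call a gate \emph{wrong} if its claimed value for $\nu$ differs from its true value on $\sigma$. Alice knows the true values in her circuit, Bob knows those in his, and both know those in the encoder.

Invoke (C7). The probe is open, so if one of the first two clauses holds, then the corresponding output gate is wrong. If the third holds, then \eqref{eq:heavy} and halving give a line $\ell$ with $E(\ell,\sigma|\ell)>G_\nu(\ell)$. By (C6), one of the encoder's outputs for $\ell$ is wrong, and the players find it by inspecting them all.

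By (C5), a wrong internal gate has a wrong predecessor, and inputs from $\alpha$, $\beta$ and $\varphi$ are not wrong. Walking down the circuit, the players reach a position $t$ with $\hat\sigma_\nu(t)\ne\sigma_t$.

\emph{Step 4: the misspelling is impossible.}
The lines through $t$ partition $\F^m\setminus\{t\}$, and $C_\sigma(t)=\sigma_t$. By (C1), (C3) and (C4),
\begin{align*}
  \sum_\xi S_\nu(\xi,C_\sigma(\xi))
  &=S_\nu(t,\sigma_t)+\sum_{\ell\ni t}\fit_\nu(t,\ell,\sigma|\ell)\\
  &\le Z^2+\sum_{\ell\ni t}Y_\nu(t,\ell,\sigma_t)
  \le Z^2+\frac{V-1}{Z}.
\end{align*}
Since $V-1\ge Z^3$, this contradicts \eqref{eq:named}. So the players have found a failing constraint.
\end{proof}

\begin{proposition}\label{prop:faults}
Given any $n_0$ inputs of $F_k$, the players can find a present fault in each, using $O(k\log^3k)$ bits and $O(k\log k)$ queries per input.
\end{proposition}

\begin{proof}
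All instances start at the root and advance together, one checkpoint layer at a time. At each layer the players apply Lemma~\ref{lem:batch} to the labellings at the current checkpoints. Instances that have stopped take part with arbitrary labellings.

For each instance, Bob sends the value of his filter on the resulting play, which gives an open probe. The players read the hint at this probe. The reading indexes a node of the next checkpoint layer. If that node is active, the instance moves to it. Otherwise the instance stops. The last layer is inactive, so every instance stops within $k$ layers. The cost so far is $O(k\log^3k)$ bits and $O(k\log k)$ queries per instance.

Suppose that an instance stopped at the active checkpoint $g$. The players follow pointers from $g$ for $k+1$ steps. If they meet an inactive node, they have found a present break. Otherwise they reach an active checkpoint $g'$. Its key differs from the reading at $g$, because that reading indexed an inactive node. Lemma~\ref{lem:expose} then gives a present flaw for $g$ and $g'$.
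\end{proof}

\begin{theorem}\label{thm:upper}
There is a query protocol for $n_0$ instances of $F_k$ that uses $O(k\log^4k)$ bits and $O(k\log^3k)$ queries per instance.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:faults}, and then treat each instance separately. Let $o$ be its present fault.

In every column $j$, query the cells in the rows $\Gamma(o)$. Discard the column if none of them holds a tag. Otherwise let $\chi_j$ be the first tag seen. Suppose that column $j$ is special with tag $\chi$. By (S3), $\Gamma(o)$ is not contained in its blank rows. By (S1), the column is not discarded and $\chi_j=\chi$. This step uses $O(k\log^3k)$ queries.

While two columns $j$ and $j'$ remain, query $\pi(j,\chi_j,j')$ and the cell of column $j'$ to which it refers. If the cell holds $\killed$, then $j'$ is not special, by (S1). Otherwise $j$ is not special, by (S2). Discard that column. This step uses $O(k\log k)$ queries.

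If no column remains, output $0$. If column $j$ remains, check (S1) and (S2) for the tag $\chi_j$ with $O(k\log k)$ queries. When (S1) holds, Lemma~\ref{lem:disperser} shows that (S3) concerns fewer than $k$ faults, and these are now publicly known. Test each of them with $O(\log k)$ queries and $O(\log^4k)$ bits. Output $1$ exactly when all three conditions hold.
\end{proof}

\subsection{The Square-Root Bound is Tight}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that $\lambda=O(\log k)$. Theorem~\ref{thm:lower} and Lemma~\ref{lem:simulation} give $D(f_k)=\Omega(k^2/\log^3k)$.

Answering each query in Theorem~\ref{thm:upper} with $\lambda+1$ bits gives $D(f_k^{n_0})=O(n_0k\log^4k)$, where $n_0=k^{80}$. For $n\ge n_0$, split the instances into $\lceil n/n_0\rceil$ batches, padding the last one.

Finally, the lower bound gives $k=O(\sqrt{D(f_k)}\log^{3/2}k)$ and $\log k=O(\log D(f_k))$. It also gives $k^{80}\le D(f_k)^{41}$ for large $k$. The last claim follows.
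\end{proof}

Conjecture~\ref{conj:weak} is therefore false, and the exponent $1/2$ in Theorem~\ref{thm:known} cannot be improved. A protocol for $f^n$ also computes any function of the $n$ values, which gives the following.

\begin{corollary}
For every $n\ge k^{80}$ and every $h:\bits^n\to\bits$, the function that applies $h$ to $n$ values of $f_k$ has complexity $O(n\sqrt{D(f_k)}\log^6D(f_k))$. In particular, the XOR lemma in Theorem~\ref{thm:known} is optimal up to logarithmic factors.
\end{corollary}

The inputs of $f_k$ are long, but the same separation occurs among functions of nearly maximal complexity.

\begin{corollary}
For every $0<\epsilon<1$ and infinitely many $s$, there is a function $g:\bits^s\times\bits^s\to\bits$ with $D(g)\ge(1-\epsilon)s$ and $D(g^n)=O_\epsilon(n\sqrt s\log^6s)$ for all $n\ge s^{41}$.
\end{corollary}

\begin{proof}
We use the condensation theorem of \citet[Theorem~1.1]{Mac26}. It states that a total Boolean matrix of complexity $c\ge4$ has a $2^s\times2^s$ submatrix of complexity at least $(1-\epsilon)(s+1)$, for some $s$ with $(\epsilon c-4)/3\le s\le c-1$. Let $g$ be such a submatrix of $f_k$. Then $D(g^n)\le D(f_k^n)$ and $s=\Omega_\epsilon(k^2/\log^3k)$. So $s^{41}\ge k^{80}$ for large $k$, and Theorem~\ref{thm:main} applies.
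\end{proof}

\appendix
\section{Details of the Lower-Bound Argument}\label{app:simulation}

We prove Lemma~\ref{lem:simulation}. The argument is the thickness simulation of \citet{RM99} and \citet{GPW18}, with the hitting rectangles of \citet{CKLM19}. The additional point is that each player knows only one of the two sets being maintained, so their choices must be coordinated by communication. Put $B=2^\lambda$, so that $B^{0.1}\ge4M$.

\subsection{Hitting Rectangles}

For $c\in\bits$, consider the following subsets of $\F_2^\lambda$, where $s$ ranges over $\F_2^{\lambda/2-1}$:
\[
  S=\{(1,0,s,0^{\lambda/2-1})\},\qquad S_c'=\{(c,1,0^{\lambda/2-1},s)\}.
\]
For every invertible $\lambda\times\lambda$ matrix $G$ over $\F_2$, the inner product equals $c$ throughout $GS\times G^{-\top}S_c'$.

\begin{lemma}\label{lem:hitting}
Let $E\subseteq\F_2^\lambda$ have size at least $B^{0.8}$, and let $G$ be a uniformly random invertible matrix. Each of $GS$ and $G^{-\top}S_c'$ meets $E$ with probability at least $1-2^{-10}$.
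\end{lemma}

\begin{proof}
The matrix $G$ maps two distinct nonzero vectors to a uniform pair of distinct nonzero vectors. So $|GS\cap E|$ is a sum of indicators with nonpositive pairwise covariances. Its mean is at least $2^{0.3\lambda-2}\ge2^{10}$, and its variance is at most its mean. Chebyshev's inequality gives the claim. The matrix $G^{-\top}$ is also uniform.
\end{proof}

\subsection{The Simulation}

\begin{proof}[Proof of Lemma~\ref{lem:simulation}]
Fix a protocol for $f$ of cost $D$. On input $(x,y,z)$, the players maintain a public node of this protocol and a public set $I\subseteq[M]$ of unqueried coordinates. Alice privately maintains a nonempty set $U\subseteq(\F_2^\lambda)^M$, and Bob privately maintains a nonempty set $U'$ of the same kind. Write $U_I$ for the projection of $U$ to the coordinates in $I$.

Call $U$ \emph{thick} if, for every $i\in I$, every element of $U_{I\setminus\{i\}}$ has at least $B^{0.8}$ extensions in $U_I$. The invariant is that both sets are thick, that every pair in $U\times U'$ reaches the current node together with $(x,y)$, and that every such pair has inner product $z_i$ at each $i\notin I$. Initially $I=[M]$ and both sets are full.

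Define the \emph{density} of $U$ as $|U_I|/B^{|I|}$. Call $i\in I$ \emph{thin} for $U$ if $|U_I|<B^{0.9}|U_{I\setminus\{i\}}|$. Until a leaf is reached, each player announces whether there is a thin coordinate for that player's set, and one of two steps follows.

\emph{Message step.}
Suppose that there is no thin coordinate, and that Alice speaks at the current node. The case of Bob is symmetric. She sends the message whose part of $U$ has the larger projection to $I$, and restricts $U$ to that part. Now $|U_I|\ge\frac12B^{0.9}|U_{I\setminus\{i\}}|$ for all $i\in I$.

She then repeatedly deletes all extensions of any element of some $U_{I\setminus\{i\}}$ that has fewer than $B^{0.8}$ of them. In total this removes at most a $2MB^{-0.1}\le1/2$ fraction of $U_I$, and it leaves a thick set. The density falls by a factor of at most $4$.

\emph{Query step.}
Otherwise a player names a thin coordinate $i$, and they query $c=z_i$. Say that a matrix $G$ suits Alice if restricting her $i$th coordinate to $GS$ preserves at least half of $U_{I\setminus\{i\}}$. Say that it suits Bob if the same holds for $U'$ and $G^{-\top}S_c'$. By thickness, Lemma~\ref{lem:hitting} and Markov's inequality, each player is suited by more than half of the matrices. They find a common one by halving, with $O(\lambda^4)$ bits. They make these restrictions and remove $i$ from $I$.

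Both sets remain thick, because changing a coordinate other than $i$ does not affect the restriction. Each density falls by a factor of at most $2$. For the player who named $i$, it rises by a factor of at least $B^{0.1}/2$.

\emph{Cost.}
The product of the two densities starts at $1$ and never exceeds $1$. Each of the at most $D$ message steps divides it by at most $4$. Each query step multiplies it by at least $B^{0.1}/4$. There are therefore at most $2D/(\lambda/10-2)=O(D/\lambda)$ query steps, and the total cost is $O(\lambda^3D)$.

\emph{Correctness.}
At a leaf the players output its label. The restrictions in a query step can be made at any coordinate of $I$, using only thickness. Applying them to all remaining coordinates, in the analysis only, gives a pair in $U\times U'$ whose vector of inner products is $z$. Together with $(x,y)$, this pair reaches the leaf. The label is therefore $F(x,y,z)$.
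\end{proof}

\end{document}
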